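# Parallel Pancakes Are the Only Obstruction to Robustly Learning Gaussian Mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which mixtures of a constant number of Gaussians on $\mathbb R^d$ can be learned quickly when a constant fraction of the data is corrupted. The worst-case running time is $d^{\Theta(k)}$ for $k$ components. The standard hard instances, known as parallel pancakes, are mixtures that share many moments with a single Gaussian. We prove that there is no other source of hardness.

For every $D$, we give a robust algorithm with running time $d^{O(D)}$ that learns an arbitrary mixture, except that it may merge a group of components whose moments look Gaussian up to degree $D$. As a consequence, every class of mixtures closed under affine maps, padding and sub-mixtures has a *pancake degree* $D$ that governs its complexity. The class can be robustly learned in time $d^{O(D)}$, and statistical query algorithms need complexity $d^{\Omega(D)}$. For example, mixtures with quantitatively independent means and arbitrary covariances can be learned with an exponent of $d$ that does not depend on $k$.

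The main new tool isolates sub-mixtures using polynomials in a single, adaptively chosen quadratic statistic.

## 1 Introduction

### 1.1 Background

A Gaussian mixture is a distribution $M=\sum_{i=1}^k w_iG_i$ on $\mathbb R^d$, where $G_i=\mathcal N(\mu_i,\Sigma_i)$ and all parameters are unknown. For fixed $k$, it can be learned from clean samples in polynomial time [MV10, BS10].

Outliers make the problem much harder. Efficient robust estimators for one Gaussian appeared in [DKK+16, LRV16]. Diakonikolas, Hopkins, Kane and Karmalkar [DHKK20], and independently Bakshi and Kothari [BK20], handled mixtures whose components have small pairwise overlap. General mixtures followed [LM21, BDJ+22]. The algorithm of [BDJ+22] runs in time $d^{O(k)}\mathrm{poly}_k(1/\epsilon)$.

The evidence that the exponent must grow with $k$ comes from one construction [DKS17]. Take a univariate mixture that matches $2k-1$ moments of $\mathcal N(0,1)$, and hide it along a random direction. Learning these *parallel pancakes* has statistical query (SQ) complexity $d^{\Omega(k)}$.

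Most mixtures do not resemble this example. Smaller exponents are known for a few special classes, such as separated mixtures with a common mean or a common covariance [BS23, ABB+24]. Each class has needed its own analysis, and no general criterion was known.

**Question 1.1.** Which Gaussian mixtures require a large exponent of $d$? Can a mixture be hard for any reason other than moment matching?

### 1.2 Our Results and Techniques

For $S\subseteq[k]$, let $w_S=\sum_{i\in S}w_i$ and let $M_S=w_S^{-1}\sum_{i\in S}w_iG_i$ be the corresponding *sub-mixture*. For a distribution $P$, let $G(P)$ be the Gaussian with the same mean and covariance, and define
$$\nu_D(P)=\sup\big\{\mathbb E_Pp-\mathbb E_{G(P)}p\ :\ \deg p\le D,\ \mathbb E_{G(P)}p^2\le1\big\}.$$
This quantity is affine invariant, and it vanishes exactly when $P$ matches the first $D$ moments of a Gaussian.

A *$(D,\epsilon)$-coarsening* of $M$ is a mixture $\sum_{S\in\mathcal P}w_S\,G(M_S)$, where $\mathcal P$ is a partition of $[k]$ with $\nu_D(M_S)\le\epsilon$ for every $S\in\mathcal P$. A *$\tau$-corruption* of $M$ is any distribution within total variation distance $\tau$ of $M$.

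Our first theorem assumes nothing about the means or covariances.

**Theorem 1.2 (Learning up to pancakes).** *For all $k$ and $D\ge4$ there is $F=F(k,D)$ with the following property. Let $\epsilon\le1/2$, and let $M$ be a mixture of $k$ Gaussians on $\mathbb R^d$ with weights at least $\epsilon$. Given samples from an $\epsilon^F$-corruption of $M$, an algorithm running in time $d^{O(D)}\epsilon^{-F}$ outputs a list of at most $\epsilon^{-F}$ mixtures of at most $k$ Gaussians. With probability $0.9$, one of them is within total variation distance $\epsilon$ of a $(D,\epsilon)$-coarsening of $M$.*

Throughout, the constants hidden in the exponent of $d$ are absolute.

Let $\mathcal C$ be a nonempty class of mixtures, in all dimensions, with at most $k$ components each. We call $\mathcal C$ *hereditary* if it is closed under invertible affine maps, under padding $M\mapsto M\otimes\mathcal N(0,1)$, and under taking sub-mixtures. The clusterable mixtures of [DHKK20] form such a class.

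We call $\mathcal C$ *$D$-rigid* if for every $\eta\in(0,1/2]$ there is $\gamma(\eta)>0$ such that every $M\in\mathcal C$ with weights at least $\eta$ satisfies
$$\nu_D(M)\le\gamma(\eta)\ \Longrightarrow\ \mathrm{TV}(M,G(M))\le\eta .$$
It is *polynomially* $D$-rigid if one can take $\gamma(\eta)=\eta^{O(1)}$. The *pancake degree* of $\mathcal C$ is the least $D\ge4$ for which it is $D$-rigid.

**Theorem 1.3 (Main Result).** *Let $\mathcal C$ be a hereditary class with pancake degree $D$.*

1. *For every $\epsilon\in(0,1/2]$ there are $\tau>0$ and $C$, independent of $d$, for which the following holds. Given samples from a $\tau$-corruption of any $M\in\mathcal C$ on $\mathbb R^d$, an algorithm running in time $Cd^{O(D)}$ outputs, with probability $0.8$, a mixture $\widehat M$ of at most $k$ Gaussians with $\mathrm{TV}(\widehat M,M)\le\epsilon$. If $\mathcal C$ is polynomially $D$-rigid, one can take $\tau=\epsilon^{F}$ and $C=\epsilon^{-F}$, where $F$ depends only on $\mathcal C$.*

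2. *If $D>4$, there is $\epsilon_0>0$ such that the following holds for every $\tau>0$ and all large $d$. Any SQ algorithm that learns $\mathcal C$ to error $\epsilon_0$ from $\tau$-corruptions makes $2^{d^{\Omega(1)}}$ queries or a query of tolerance $d^{-\Omega(D)}$.*

Thus the exponent of $d$ is determined, up to an absolute factor, by a question about moments. If $\mathcal C$ is also closed under one-dimensional marginals, that question is univariate, and the hard instances are those of [DKS17] (Proposition A.1).

**Corollary 1.4.** *The classes below are polynomially $D$-rigid for the stated $D$, so they can be robustly learned in time $d^{O(D)}\mathrm{poly}(1/\epsilon)$. In cases (a), (b), (d) and (f), $D$ equals the pancake degree.*

| | Class of mixtures with at most $k$ components | $D$ |
|---|---|---|
| (a) | all mixtures, $k\ge2$ | $2k$ |
| (b) | a common mean | $4$ |
| (c) | $\kappa$-independent means, for fixed $\kappa>0$ | $5$ |
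| (d) | at most two distinct means, $k$ even | $2k$ |
| (e) | a common covariance, weights at least $w$ | $O(\log(1/w))$ |
| (f) | the hereditary class generated by one mixture $M$ | $\max\{4,m+1\}$ |

*In (f), $m$ is the largest number of moments that a non-Gaussian sub-mixture of $M$ shares with a Gaussian (zero if there is no such sub-mixture).*

In (c), we require for each $i$ a direction $u\neq 0$ in which all means other than $\mu_i$ coincide, and in which $\langle u,\mu_i-\mu_j\rangle^2\ge\kappa\max_l\langle u,\Sigma_lu\rangle$ for $j\ne i$. Every mixture with affinely independent means satisfies this for some $\kappa$.

Case (a) recovers the bound of [BDJ+22]. Cases (b) and (e) remove the separation assumption from both main results of [ABB+24], and (e) lowers their time exponent from $O(\log^2(1/w))$ to $O(\log(1/w))$. Case (c) extends the nondegeneracy condition of [HK13] from spherical to arbitrary covariances, for fixed $k$. Case (d) shows that a second mean already restores the full worst-case hardness.

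Our results concern the exponent of $d$. The exponent $F$ is large, and we do not compute it. Even for polynomially rigid classes the error is $\tau^{1/F}$, whereas [DHKK20, LM22] obtain $\tilde O(\tau)$ under additional assumptions. The lower bound applies only to SQ algorithms.

**Our Techniques.** Suppose first that the means, and the matrices $\Sigma_j-\mathrm{Id}$, have bounded Euclidean norm. We can then robustly estimate the Hermite tensors of $M$ up to order $D$. These show whether $M$ itself looks Gaussian. The difficulty is to see inside $M$, since its components may overlap almost completely and cannot be clustered.

*Isolating sub-mixtures.* Let $q(x)$ be a known scalar statistic, and let $\varphi$ be a univariate polynomial. Estimating $\mathbb E[\varphi(q(X))\mathrm{He}_m(X)]$ costs $d^{O(m)}$, whatever the degree of $\varphi$. We group the components by the law of $q$. For each group, we find a signed weight $\varphi(q)$ that cancels all other groups and leaves the moments of this group unchanged. The degree of $\varphi$ grows with $k$, but it never enters the exponent of $d$.

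*Flat statistics.* Linear statistics are not enough, because two covariances may differ substantially in Frobenius norm while nearly agreeing in every direction. We therefore allow $q$ to have a quadratic part. Isolation still works if this part has very small operator norm.

*Making progress.* If an isolated group does not look Gaussian, a singular vector of one of its moment tensors distinguishes two of its components. This may be a matrix of large operator norm. In that case, either its small eigenvalues already distinguish the pair, or one of its eigenvectors does. Each pair is distinguished once and passes from a matrix to a vector at most once, so the search ends within $k^2$ rounds.

*General mixtures.* If two covariances are far apart, or a component is very thin, we split the mixture and recurse. For the lower bound, the adversary uses the corruptions to turn approximate moment matching into exact matching.

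### 1.3 Related and Prior Work

The closest work is [BDJ+22] and [ABB+24]. Our outer recursion follows [BDJ+22]: whiten, split by Frobenius distance, estimate parameters, and split along thin directions. The underlying types of separation were identified in [DHKK20, BK20], and list decoding in Frobenius norm was used for mixtures in [DKL+23]. We replace the parameter estimation step of [BDJ+22], which uses moments of order $\Theta(k)$ on every instance.

The univariate facts behind Corollary 1.4(b) and (e) are due to [ABB+24] and [BS23], respectively. An SQ lower bound for case (e) appears in [DKK+25].

The differential operators in Lemma 5.2 come from [LM21], and pigeonholing over scales was used for mixtures in [MV10]. Reweighted moments appear in [BV08, GVX14]. Iterative discovery of directions, with matching lower bounds, has been developed for multi-index models [DIKR25, DLB25]. Those models have a hidden subspace of bounded dimension, which a Gaussian mixture need not have.

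Algorithms that are also polynomial in $k$ are known for smoothed mixtures with $d=\Omega(k^2)$ [GHK15] and for location mixtures [DD26]. Those results are incomparable to ours.

### 1.4 Organization

Section 2 collects known facts. Section 3 derives Theorem 1.2 from a lemma about bounded mixtures. Section 4 proves that lemma, using tools established in Section 5. Section 6 gives the lower bound, and Section 7 completes the proof of Theorem 1.3. Corollary 1.4 is proved in Appendix A.

## 2 Preliminaries

**Notation.** For a vector, matrix or tensor, $\|\cdot\|$ is the Euclidean norm of its entries. The operator norm is $\|\cdot\|_{\rm op}$. Components are nonsingular unless stated otherwise, and $B_j=\Sigma_j-\mathrm{Id}$. Algorithms receive independent samples from the corrupted distribution $\widetilde M$. We count arithmetic operations and ignore numerical precision in eigendecompositions and semidefinite programs.

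Define symmetric tensors $\mathrm{He}_m(x)$ and $H_m(\mu,B)$ by
$$e^{\langle z,x\rangle-\|z\|^2/2}=\sum_m\frac{\langle \mathrm{He}_m(x),z^{\otimes m}\rangle}{m!},\qquad e^{\langle z,\mu\rangle+\langle z,Bz\rangle/2}=\sum_m\frac{\langle H_m(\mu,B),z^{\otimes m}\rangle}{m!}.$$
Then $\mathbb E_{G_j}\mathrm{He}_m=H_m(\mu_j,B_j)$. The tensor $H_m(\mu,B)$ is a fixed linear combination of symmetrized tensor products of copies of $\mu$ and $B$. Its norm and Lipschitz constant are therefore bounded by polynomials in $\|\mu\|$ and $\|B\|$ that do not depend on $d$.

If $P$ has mean $\mu$ and covariance $\Sigma$, define symmetric tensors $K_m(P)$ by
$$\sum_m\frac{\langle K_m(P),z^{\otimes m}\rangle}{m!}=e^{-\langle z,\mu\rangle-\langle z,\Sigma z\rangle/2}\ \mathbb E_Pe^{\langle z,X\rangle}.\tag{2.1}$$
For a mixture, $K_m(M)=\sum_jw_jH_m(\mu_j-\mu,\Sigma_j-\Sigma)$. Orthogonality of Hermite polynomials gives
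$$\nu_D(P)^2=\sum_{m=3}^D\frac1{m!}\big\|(\Sigma^{-1/2})^{\otimes m}K_m(P)\big\|^2.\tag{2.2}$$

We use four known algorithms. Each has polynomial time and sample complexity and succeeds with probability $0.99$. In Facts 2.1 and 2.2, repetition reduces the failure probability at logarithmic cost.

**Fact 2.1 (Robust mean [DKK+17, SCV18]).** Let $P$ have covariance at most $\sigma^2\mathrm{Id}$, and let $\tau$ be below an absolute constant. From a $\tau$-corruption of $P$, the mean of $P$ can be estimated to Euclidean error $O(\sigma\sqrt\tau)$.

**Fact 2.2 (List decoding [CSV17]).** Let $P$ have covariance at most $\sigma^2\mathrm{Id}$. From any distribution that dominates $\alpha P$ as a measure, one can compute $O(1/\alpha)$ points, one of which is within $O(\sigma/\alpha)$ of the mean of $P$.

**Fact 2.3 (Whitening [KS17]).** There is an absolute constant $C$ such that the following holds. Let $M$ be a Gaussian mixture with weights at least $w\le1/2$, mean $\mu$ and covariance $\Sigma$. From a $w^C$-corruption of $M$, one can compute in time $\mathrm{poly}(d/w)$ estimates with $\|\Sigma^{-1/2}(\hat\mu-\mu)\|\le0.1$ and $0.9\Sigma\preceq\hat\Sigma\preceq1.1\Sigma$.

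This is their theorem for certifiably subgaussian distributions. It applies because, for even $t$, the polynomial $(t-1)!!\,w^{1-t/2}\langle v,\Sigma v\rangle^{t/2}-\mathbb E_M\langle X-\mu,v\rangle^t$ is a sum of squares in $v$.

**Fact 2.4 (Hypothesis selection [DK14]).** Given samples from $\widetilde M$ and a list of Gaussian mixtures, one of which is $\eta$-close to $\widetilde M$, one can select a member that is $O(\eta)$-close to $\widetilde M$.

We also need two analytic facts.

**Fact 2.5.** If $\Sigma\succeq\lambda\mathrm{Id}$ with $\lambda\le1$, and $\|\mu-\mu'\|,\|\Sigma-\Sigma'\|\le\delta\le\lambda/2$, then $\mathrm{TV}(\mathcal N(\mu,\Sigma),\mathcal N(\mu',\Sigma'))=O(\delta/\lambda)$. This follows from Pinsker's inequality.

**Fact 2.6 ([BCR98, Section 2.6]).** A positive, nondecreasing, semialgebraic function $\gamma$ on $(0,1/2]$ satisfies $\gamma(s)\ge s^C$ for some constant $C$.

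## 3 Robustly Learning a Coarsening

Call $M$ *$\xi$-bounded* if $w_j\ge\xi$ and $\|\mu_j\|,\|B_j\|\le1/\xi$ for all $j$. The following lemma is the core of the paper.

**Lemma 3.1 (See proof in Section 4).** *For all $k,D$ there is $F_1$ such that the following holds for $\xi\le1/F_1$. Given a $\xi^{F_1}$-corruption of a $\xi$-bounded mixture of $k$ Gaussians, an algorithm running in time $d^{O(D)}\xi^{-F_1}$ outputs at most $\xi^{-F_1}$ pairs $(\hat\mu,\hat\Sigma)$. With probability $0.99$, there is a partition $\mathcal P$ of $[k]$ such that every $S\in\mathcal P$ satisfies:*

1. *$\|K_m(M_S)\|\le\xi$ for $3\le m\le D$;*
2. *the mean and covariance of $M_S$ are each within $\xi$ of the corresponding entry of one output pair.*

**Proof of Theorem 1.2.** We use induction on $k$. Let $F'$ be the largest exponent needed for fewer components, with $F'=1$ if $k=1$. Put
$$\tau'=(\epsilon/4)^{F'},\qquad\beta=\epsilon\tau'/6.$$
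The corruption rate $\tau\le\beta$ is chosen last. The conclusion is affine invariant, so we may change coordinates freely.

**Splits.** A set $E\subseteq\mathbb R^d$ is a *split* if $[k]$ has a partition into nonempty sets $I,J$ such that $G_i(E)\ge1-\beta$ for $i\in I$ and $G_i(E)\le\beta$ for $i\in J$.

If $E$ is a split, the restriction of $\widetilde M$ to $E$ is within $2\tau+\beta\le\epsilon\tau'/2$ of $w_IM_I$ in total mass. Hence $\widetilde M(E)\ge\epsilon/2$, and $\widetilde M(\cdot\mid E)$ is a $\tau'$-corruption of $M_I$. The same holds for the complement of $E$ and $M_J$.

The algorithm will propose $\mathrm{poly}(1/\epsilon)$ sets. For each proposal and each choice of $|I|$, it recurses on both sides with parameter $\epsilon/4$, using rejection sampling. It outputs all convex combinations of one result from each side, with coefficients on an $(\epsilon/4)$-grid. Coarsenings of $M_I$ and $M_J$ combine to a coarsening of $M$. It therefore suffices either to propose a split or to output a suitable mixture directly.

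**Step 1: Whitening.** By Fact 2.3 we may assume that
$$\mathrm{Cov}(M)\succeq0.9\,\mathrm{Id},\qquad Q:=\mathbb E_MXX^\top\preceq1.2\,\mathrm{Id}.$$
Then $Q_i:=\Sigma_i+\mu_i\mu_i^\top\preceq R_0\mathrm{Id}$, where $R_0=2/\epsilon$. For symmetric $A$ with $\|A\|=1$,
$$\mathrm{Var}_{G_i}\langle A,XX^\top\rangle=2\|\Sigma_i^{1/2}A\Sigma_i^{1/2}\|^2+4\|\Sigma_i^{1/2}A\mu_i\|^2\le6R_0^2.\tag{3.1}$$

**Step 2: Distant second moments.** The measure $w_iG_i\cdot\min\{1,d\widetilde M/dM\}$ is dominated by $\widetilde M$ and has mass at least $w_i/2$. After normalization, its density with respect to $G_i$ is at most $2$. Applying Fact 2.2 to $XX^\top$ and using (3.1), we obtain a list that contains, for every $i$, a symmetric $\hat Q_i$ with
$$\|\hat Q_i-Q_i\|\le R_1=\mathrm{poly}(1/\epsilon).$$

Suppose that $\|Q_i-Q_j\|>R_2$ for some $i,j$, and let $A$ be $\hat Q_i-\hat Q_j$ scaled to unit norm. The numbers $\langle A,Q_l\rangle$ span a range of length at least $R_2-4R_1$. So two consecutive ones, with indices $l,l'$, differ by at least $(R_2-4R_1)/k$. The threshold $\langle A,\hat Q_l+\hat Q_{l'}\rangle/2$ is then at distance at least $(R_2-4R_1)/(2k)-R_1$ from all of them.

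For a suitable $R_2=\mathrm{poly}(1/\beta)$, Chebyshev's inequality and (3.1) show that thresholding $\langle A,xx^\top\rangle$ gives a split. We propose this set for every quadruple from the list. From now on we may assume that $\|Q_i-Q_j\|\le R_2$ for all $i,j$.

**Step 3: Passing to a bounded mixture.** Now $XX^\top$ has covariance at most $(6R_0^2+R_2^2)\mathrm{Id}$ under $M$. Fact 2.1 gives a symmetric $\hat Q$ with $\|\hat Q-Q\|\le0.1$. After applying the map $x\mapsto\hat Q^{-1/2}x$, we have
$$\mathrm{Cov}(M)\succeq\tfrac12\mathrm{Id},\qquad\|\mu_i\|,\|B_i\|\le R:=2(R_2+R_0+1).$$
Set
$$\Gamma=16/\beta^2,\qquad r_0=\Gamma^{-k}/2,\qquad\lambda=\epsilon r_0^2/3,\qquad\xi=\min\{1/R,\ c\,\epsilon\lambda^D\},$$
where $c=c(k,D)$ is small. Let $\tau$ be a sufficiently large power of $\xi$. Run Lemma 3.1, and let $\mathcal P$ be the partition it guarantees.

**Step 4: No part is thin.** We output every mixture of at most $k$ nonsingular Gaussians from the resulting list, with weights from an $(\epsilon/4)$-net of the simplex.

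Suppose that $\mathrm{Cov}(M_S)\succeq\lambda\mathrm{Id}$ for all $S\in\mathcal P$. Then (2.2) gives $\nu_D(M_S)\le\xi\lambda^{-D/2}\le\epsilon$, so $\mathcal P$ defines a $(D,\epsilon)$-coarsening. By Fact 2.5, one of the outputs is $\epsilon$-close to it.

**Step 5: Some part is thin.** Otherwise, some $\mathrm{Cov}(M_S)$ has an eigenvalue below $\lambda$. Let $v$ be a unit bottom eigenvector of its estimate. The variance of $M_S$ along $v$ is at most $\lambda+2\xi\le3\lambda$.

Write $\mathcal N(m_j,\sigma_j^2)$ for the marginal of $G_j$ along $v$, and relabel so that $1\in S$. Then $\sigma_1^2\le3\lambda/\epsilon=r_0^2$. Put
$$\rho_j=|m_j-m_1|+\sigma_j.$$
We have $\rho_1\le r_0$. We also have $\max_j\rho_j\ge1/2=r_0\Gamma^k$, because $M$ has variance at least $1/2$ along $v$. By pigeonhole, there is $r\in\{r_0,r_0\Gamma,\dots,r_0\Gamma^{k-1}\}$ such that no $\rho_j$ lies in $(r,\Gamma r)$. Both sides of this gap are occupied.

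Choose $x_0$ with $|x_0-m_1|\le r_0$, and let
$$h=r\sqrt\Gamma,\qquad E=\{x:|\langle v,x\rangle-x_0|\le h\}.$$

- If $\rho_j\le r$, Markov's inequality gives $G_j(E)\ge1-2r/h\ge1-\beta$.
- If $\rho_j\ge\Gamma r$, we use that the density of $\mathcal N(m_j,\sigma_j^2)$ at $y$ is at most $1/(|y-m_j|+\sigma_j)$. On $[x_0-h,x_0+h]$ this is at most $1/(\rho_j-2h)\le2/(\Gamma r)$. Hence $G_j(E)\le4/\sqrt\Gamma=\beta$.

Thus $E$ is a split. We propose it for every listed $\hat\Sigma$, every $r$, and every $x_0$ in an $r_0$-grid of $[-R,R]$.

**Complexity.** All parameters are bounded by powers of $1/\epsilon$ depending only on $k$ and $D$, and the recursion has depth less than $k$. We stop any branch that exceeds its time bound or attempts an undefined operation. The total time is $d^{O(D)}\epsilon^{-F}$.

The relevant branch succeeds with probability at least $0.75$. Running the algorithm twice and joining the lists raises this above $0.9$. ∎

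## 4 Finding the Sub-mixtures of a Bounded Mixture

**Notation.** In this section and the next, $M$ is $\xi$-bounded and $\xi$ is small in terms of $k$ and $D$. We write $A\lesssim B$ if $A\le\xi^{-C}B$ for some $C=C(k,D)$.

A *feature* is a function
$$q(x)=\langle v,x\rangle+\langle Z,xx^\top-\mathrm{Id}\rangle,$$
where $Z$ is symmetric and $\|v\|,\|Z\|\le1$. It is *$\theta$-flat* if $\|Z\|_{\rm op}\le\theta$. The *signature* of component $j$ is the point
$$(a_j,b_j)=\big(\langle v,\mu_j\rangle+\langle Z,B_j\rangle,\ \ \langle v,\Sigma_jv\rangle+2\|Z\|^2\big)\in\mathbb R^2.$$
For a flat feature, these are approximately the mean and variance of $q$ under $G_j$.

We state five lemmas, all proved in Section 5. The first two give access to the moments of sub-mixtures.

**Lemma 4.1 (Isolation).** *There are constants $N,C_1$, depending on $k,D$, with the following property. Let $q$ be $\theta$-flat, and let $s\le\xi$ and $\theta,s'\le1$. Suppose that $[k]$ is partitioned so that signatures in the same part are within $s'$, and signatures in different parts are at least $s$ apart. Then for each part $S$ there is a polynomial $\varphi$ of degree less than $N$, with coefficients at most $s^{-C_1}$ in absolute value, such that*
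$$\big\|\mathbb E_M[\varphi(q)\,\mathrm{He}_m]-w_S\,\mathbb E_{M_S}\mathrm{He}_m\big\|\le s^{-C_1}(s'+\theta)\qquad(0\le m\le D).$$

**Lemma 4.2 (Variance bound).** *For every feature $q$, all $p<N$ and $m\le D$, and every tensor $T$ of unit norm, $\mathbb E_M[q^{2p}\langle T,\mathrm{He}_m\rangle^2]\lesssim1$.*

The other three find and combine statistics that tell components apart. A unit vector $u$ is a *$\sigma$-witness* for the pair $\{j,l\}$ if
$$|\langle u,\mu_j-\mu_l\rangle|\ge\sigma\quad\text{or}\quad|\langle u,(B_j-B_l)u\rangle|\ge\sigma.$$
A symmetric matrix $Y$ with $\|Y\|\le1$ is a $\sigma$-witness if $|\langle Y,B_j-B_l\rangle|\ge\sigma$.

**Lemma 4.3 (Finding a witness).** *There is $C_0\ge1$, depending on $k,D$, with the following property. Suppose that $\|K_m(M_S)\|>\xi$ for some $3\le m\le D$, and let $\hat K$ be a symmetric tensor within $\xi/2$ of $K_m(M_S)$. Flatten $\hat K$ as a $d\times d^{m-1}$ matrix and as a $d^2\times d^{m-2}$ matrix. Then one of the top $\lceil\xi^{-C_0}\rceil$ left singular vectors of one of these matrices is a $\xi^{C_0}$-witness for a pair in $S$.*

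**Lemma 4.4 (Flattening a witness).** *Let the matrix $Y$ be a $\sigma$-witness for a pair. Obtain $Y^{\le\theta}$ by setting to zero all eigenvalues of absolute value greater than $\theta$. Then either $Y^{\le\theta}$ is a $(\sigma/2)$-witness for the pair, or one of the at most $\theta^{-2}$ removed eigenvectors is a $(\sigma\theta/2)$-witness for it.*

**Lemma 4.5 (Combining witnesses).** *Let $W$ be a list of at most $k^2$ elements, each a unit vector $u_i$ or a symmetric matrix $Y_i$ with $\|Y_i\|\le1$ and $\|Y_i\|_{\rm op}\le\theta$. Consider the $\theta$-flat features with*
$$v=\sum c_iu_i,\qquad Z=\sum c_iY_i,\qquad c_i\in\tfrac1{2k^4}\{0,1,\dots,2k^2\}.$$
*For one of them, every pair with a $\sigma$-witness in $W$ has signatures at least $c\sigma$ apart, where $c=c(k)>0$.*

**The algorithm.** We explore a tree of depth $k^2$. Each node holds a list $W$ of vectors and matrices. The root has depth $1$ and an empty list.

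Let $L=L(k,D)$ be a large constant, and let $\sigma_1=\xi^{C_0}$. At depth $r$ we use the scales
$$s_0=\sigma_r^2,\qquad s_{i+1}=s_i^L,\qquad\theta=s_{k^2},\qquad\sigma_{r+1}=\sigma_r\theta/2.$$
Each node performs the following steps.

1. For each matrix $Y\in W$ and each eigenvector removed in forming $Y^{\le\theta}$, create a child in which this eigenvector replaces $Y$.
2. Form the features of Lemma 4.5 from the vectors in $W$ and the matrices $Y^{\le\theta}$. For each such feature $q$, use fresh samples to estimate the symmetric tensors $\mathbb E_M[q^p\mathrm{He}_m]$, for $p<N$ and $m\le D$, to accuracy $\theta$.
3. For each $q$, try every polynomial $\varphi$ of degree less than $N$ whose coefficients are multiples of $\theta$ of absolute value at most $\theta^{-C_1}$. Treat the resulting estimates of $\mathbb E_M[\varphi(q)\mathrm{He}_m]$ as those of $w_S\mathbb E_{M_S}\mathrm{He}_m$ for an unknown $S$. Divide by the estimate for $m=0$, skipping $\varphi$ if it is zero. Compute the implied mean $\hat\mu$, covariance $\hat\Sigma$ and, by (2.1), tensors $\hat K_3,\dots,\hat K_D$.
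4. Output each pair $(\hat\mu,\hat\Sigma)$. For each singular vector that Lemma 4.3 associates with one of the $\hat K_m$, create a child by appending it to $W$.

**Proof of Lemma 3.1.** Every scale is at least a fixed power of $\xi$, so the tree has $\lesssim1$ nodes. By Lemma 4.2 and Fact 2.1, if $F_1$ is large then all estimates in step 2 are accurate with probability $0.99$. The total time is $d^{O(D)}\xi^{-F_1}$. Assume from now on that the estimates are accurate.

We follow a path from the root and maintain the following invariant. At depth $r$, the elements of $W$ are assigned to distinct pairs of components, and each is a $\sigma_r$-witness for its pair. The *potential* is the number of elements of $W$ plus the number of those that are vectors. It is at most $k^2-k$. We show that each node on the path either gives the conclusion of the lemma or has a child that satisfies the invariant with larger potential. This suffices.

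Suppose that some $Y^{\le\theta}$ fails to be a $(\sigma_r/2)$-witness for its pair. By Lemma 4.4, one of the children from step 1 satisfies the invariant, and its potential is larger.

Otherwise, Lemma 4.5 gives a feature $q$ under which all assigned pairs have signatures at least $c\sigma_r/2\ge s_0$ apart. There are fewer than $k^2$ pairs, so for some $i<k^2$ no distance between signatures lies in $(s_{i+1},s_i)$. Since $2s_{i+1}<s_i$, having distance at most $s_{i+1}$ is an equivalence relation. Let $\mathcal P$ be the resulting partition. No assigned pair lies inside a part.

Fix $S\in\mathcal P$. Apply Lemma 4.1 with $s=s_i$ and $s'=s_i^L\ge\theta$, and round the coefficients of $\varphi$ toward zero onto the grid. The errors from isolation, rounding and estimation sum to $\lesssim s_i^{L-C_1}$.

We have $w_S\ge\xi$, and all the true tensors have norm $\lesssim1$. Hence $\hat\mu$, $\hat\Sigma$ and the $\hat K_m$ also have error $\lesssim s_i^{L-C_1}$. Since $s_i\le\xi$, this error is at most $\xi/2$ when $L$ is large. So property 2 holds for $\mathcal P$.

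If property 1 also holds, we are done. If it fails for some $S$, then Lemma 4.3 shows that a child from step 4 contains a $\xi^{C_0}$-witness for a pair inside $S$. That pair was unassigned, so this child satisfies the invariant with larger potential. ∎

## 5 Toolkit: Isolation and Witnesses

### 5.1 Isolating Polynomials

For a formal power series $f(t)$, let $[t^p]f$ denote the coefficient of $t^p$. Set $N=(D+1)(2^k-1)$.

**Lemma 5.1.** *Let $q$ be $\theta$-flat with $\theta\le 1$. For $p<N$ and $m\le D$,*
$$\Big\|\tfrac1{p!}\mathbb E_{G_j}[q^p\mathrm{He}_m]-[t^p]\Big(e^{a_jt+b_jt^2/2}\,H_m(\mu_j+t\Sigma_jv,\ B_j+2t\Sigma_jZ\Sigma_j)\Big)\Big\|\lesssim\theta.$$

*Proof.* Drop the index $j$, and write $X=\mu+\Sigma^{1/2}g$ with $g$ standard Gaussian. Put
$$Z'=\Sigma^{1/2}Z\Sigma^{1/2},\qquad y=\Sigma^{1/2}(v+2Z\mu).$$
Then
$$q(X)=a+\langle\mu,Z\mu\rangle+\langle y,g\rangle+\langle Z',gg^\top-\mathrm{Id}\rangle.$$
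Let $U=(\mathrm{Id}-2tZ')^{-1}$. For small $t$, evaluating the Gaussian integral $\mathbb E\,e^{tq(X)+\langle z,X\rangle}$ gives
$$\mathbb E[e^{tq}\mathrm{He}_m]=e^{\psi(t)}\,H_m\big(\mu+t\Sigma^{1/2}Uy,\ \ \Sigma^{1/2}U\Sigma^{1/2}-\mathrm{Id}\big),$$
where
$$\psi(t)=t\big(a+\langle\mu,Z\mu\rangle\big)+\frac{t^2}2\langle y,Uy\rangle+\sum_{r\ge2}\frac{(2t)^r}{2r}\mathrm{tr}\,Z'^r.$$

We have $\|Z'\|\lesssim1$ and $\|Z'\|_{\rm op}\lesssim\theta$. For $r\le N$, each of the following is therefore $\lesssim\theta$:

- $\|Z\mu\|$, and $\|Z'^ry\|$ for $r\ge1$;
- $\|Z'^r\|$ for $r\ge2$, and $|\mathrm{tr}\,Z'^r|$ for $r\ge3$;
- $|\mathrm{tr}\,Z'^2-\|Z\|^2|=|2\,\mathrm{tr}(Z^2B)+\mathrm{tr}(ZBZB)|$.

Expand $U$ as a geometric series. Up to order $N$, the coefficients of $\psi$ and of the two arguments of $H_m$ are within $\lesssim\theta$ of those of
$$at+bt^2/2,\qquad\mu+t\Sigma v,\qquad B+2t\Sigma Z\Sigma,$$
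respectively. All these coefficients have norm $\lesssim1$. The coefficient of $t^p$ in $e^\psi H_m$ is a fixed polynomial expression in them, which proves the claim. ∎

**Lemma 5.2.** *Let $(a_j,b_j)$ be at most $k$ points of norm $\lesssim1$ that are pairwise at least $s$ apart, where $s\le\xi$. Put $f_{j,r}(t)=t^re^{a_jt+b_jt^2/2}$ for $0\le r\le D$. For each $j_0$ there is a functional*
$$\Lambda f=\sum_{p<N}\lambda_p[t^p]f,\qquad|\lambda_p|\le s^{-C(k,D)},$$
*such that $\Lambda f_{j_0,0}=1$ and $\Lambda f_{j,r}=0$ for all other $(j,r)$.*

*Proof.* Let $\partial_j=\frac d{dt}-(a_j+b_jt)$, and consider a function $P(t)f_{l,0}(t)$ with $P$ a nonzero polynomial. If $l=j$, then $\partial_j$ replaces $P$ by its derivative. If $l\ne j$, it replaces $P$ by a nonzero polynomial of degree at most $\deg P+1$.

Applying large powers of all but one of the $\partial_j$ shows that the $f_{j,r}$ are linearly independent. They are all annihilated by
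$$\cdots\,\partial_3^{4(D+1)}\,\partial_2^{2(D+1)}\,\partial_1^{D+1},$$
which is a monic differential operator of order at most $N$ with polynomial coefficients. By uniqueness for linear differential equations, a linear combination of the $f_{j,r}$ whose first $N$ Taylor coefficients vanish is zero. So the matrix of these Taylor coefficients has full column rank whenever the points are distinct.

Minimize its least singular value over configurations in $[-1,1]^2$ whose pairwise distances are at least $s$, and cap the result at $1$. This gives a nondecreasing semialgebraic function of $s$, which is positive by compactness. By Fact 2.6 it is at least $s^{C}$. The required functional is a row of the pseudoinverse.

For points in $[-A,A]^2$ with $1\le A\lesssim1$, substitute $t\mapsto t/A$. This moves the points into the unit square and leaves them at least $s/A^2$ apart. Since $s\le\xi$, only the exponent changes. ∎

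**Proof of Lemma 4.1.** Apply Lemma 5.2 to one signature from each part, with $j_0$ the representative of $S$. Set $\varphi(x)=\sum_p\lambda_px^p/p!$.

For each $j$, we can write
$$H_m(\mu_j+t\Sigma_jv,\ B_j+2t\Sigma_jZ\Sigma_j)=\sum_{r\le m}t^rT_{j,r},$$
where $\|T_{j,r}\|\lesssim1$ and $T_{j,0}=\mathbb E_{G_j}\mathrm{He}_m$. Replacing $(a_j,b_j)$ by the signature of its representative changes the first $N$ Taylor coefficients in Lemma 5.1 by $\lesssim s'$. Applying $\Lambda$ gives
$$\big\|\mathbb E_{G_j}[\varphi(q)\mathrm{He}_m]-\mathbf 1_{j\in S}\,T_{j,0}\big\|\lesssim s^{-C}(s'+\theta).$$
Sum over $j$ with weights $w_j$, and absorb the powers of $\xi$ into $s^{-C_1}$. ∎

**Proof of Lemma 4.2.** Under $G_j$, the generating function of $\mathrm{He}_m$ gives
$$\mathrm{He}_m(X)=\sum_r\binom mr\,\mathrm{Sym}\Big(H_{m-r}(\mu_j,B_j)\otimes(\Sigma_j^{1/2})^{\otimes r}\mathrm{He}_r(g)\Big).$$
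Pairing a summand with $T$ gives $\langle T',\mathrm{He}_r(g)\rangle$ for a tensor with $\|T'\|\lesssim1$. This has second moment at most $r!\|T'\|^2$. Hence $\langle T,\mathrm{He}_m\rangle$ has $L^2(G_j)$ norm $\lesssim1$. The same holds for $q=\langle v,\mathrm{He}_1\rangle+\langle Z,\mathrm{He}_2\rangle$.

Both are polynomials of bounded degree in $g$. Gaussian hypercontractivity and Cauchy–Schwarz finish the proof. ∎

### 5.2 Witnesses

**Proof of Lemma 4.3.** Let $\bar w_j=w_j/w_S$, and let $\mu_S,\Sigma_S$ be the mean and covariance of $M_S$. With sums over $l\in S$,
$$\mu_j-\mu_S=\sum_l\bar w_l(\mu_j-\mu_l),\qquad\Sigma_j-\Sigma_S=\sum_l\bar w_l(B_j-B_l)-\sum_l\bar w_l(\mu_l-\mu_S)^{\otimes2}.$$
So $K=K_m(M_S)$ is a linear combination of symmetrized tensor products in which every factor is a difference $\mu_j-\mu_l$ or $B_j-B_l$ with $j,l\in S$. The total absolute value of the coefficients is bounded in terms of $D$.

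Since $\langle\hat K,K\rangle\ge\xi^2/2$, one of these products has inner product $\gtrsim1$ with $\hat K$ in absolute value. Let $\Delta$ be its first factor, and let $A$ be the flattening of $\hat K$ whose rows are indexed like $\Delta$. The other factors have norm $\lesssim1$, so
$$g:=\|A^\top\Delta\|\gtrsim1.$$

Let $\rho_1\ge\rho_2\ge\cdots$ be the singular values of $A$, with left singular vectors $u_i$. Then
$$g^2=\sum_i\rho_i^2\langle u_i,\Delta\rangle^2,\qquad\rho_i^2\le\|\hat K\|^2/i.$$
The terms with $i>2\|\hat K\|^2\|\Delta\|^2/g^2$ contribute at most $g^2/2$. Hence some $i\lesssim1$ with $\rho_i>0$ satisfies
$$\langle u_i,\Delta\rangle^2\ge\frac{g^2}{2\|\hat K\|^2}\gtrsim1.$$
For the second flattening, this $u_i$ is a symmetric matrix because $\hat K$ is symmetric. ∎

**Proof of Lemma 4.4.** Let $\lambda_i,u_i$ be the removed eigenpairs. If the first alternative fails, then
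$$\Big|\sum_i\lambda_i\langle u_i,(B_j-B_l)u_i\rangle\Big|\ge\sigma/2.$$
Since $\sum_i|\lambda_i|\le\sum_i\lambda_i^2/\theta\le1/\theta$, one of the $u_i$ is a $(\sigma\theta/2)$-witness. ∎

**Proof of Lemma 4.5.** For a pair with a witness, one of $a_j-a_l$ and $b_j-b_l$ is a polynomial in $(c_i)$ of degree at most two with a coefficient of absolute value at least $\sigma$. Normalize each such polynomial so that its largest coefficient has absolute value $1$.

Their product is nonzero and has degree less than $2k^2$, so it does not vanish on the whole grid. The maximum over the grid of the smallest of their absolute values is therefore positive. This quantity is continuous in the normalized coefficients, which range over a compact set depending only on $k$. So it is at least some $c(k)>0$. ∎

## 6 From Small Moments to Hardness

An SQ algorithm submits functions $f:\mathbb R^d\to[-1,1]$ and receives their expectations up to an additive tolerance. We use the following consequence of the main theorem of [DKRS23], which extends [DKS17].

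**Fact 6.1.** There is an absolute constant $c>0$ with the following property. Fix $r$, $m\ge2$ and a distribution $A$ on $\mathbb R^r$ that matches the moments of $\mathcal N(0,\mathrm{Id}_r)$ up to degree $m$. Let $d$ be sufficiently large. Any SQ algorithm that distinguishes $\mathcal N(0,\mathrm{Id}_d)$ from a uniformly random rotation of $A\otimes\mathcal N(0,\mathrm{Id}_{d-r})$ with probability $2/3$ makes $2^{d^c}$ queries or a query of tolerance at most $d^{-cm}$.

The next lemma uses a standard duality argument. Its bound does not depend on $r$.

**Lemma 6.2.** *Let $P$ be a distribution on $\mathbb R^r$ with mean zero and identity covariance, and let $\tau\in(0,1)$. If $\nu_m(P)\le3^{-m}\tau$, then some $\tau$-corruption of $P$ matches the moments of $G=\mathcal N(0,\mathrm{Id}_r)$ up to degree $m$ exactly.*

*Proof.* For a polynomial $p$ of degree at most $m$, hypercontractivity and Hölder's inequality give $\|p\|_{L^2(G)}\le3^m\|p\|_{L^1(G)}$. Hence
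$$|\mathbb E_Pp-\mathbb E_Gp|\le\tau\|p\|_{L^1(G)}.$$
By the Hahn–Banach theorem, there is a function $f$ with $|f|\le\tau$ such that $\mathbb E_G[fp]=\mathbb E_Pp-\mathbb E_Gp$ for all such $p$. Let
$$A=(1-\tau)P+\big(\tau-(1-\tau)f\big)\,G.$$
This measure is nonnegative, and it satisfies $\mathbb E_Ap=\mathbb E_Gp$ for all $p$ of degree at most $m$. In particular, it is a probability distribution. It dominates $(1-\tau)P$, so it is a $\tau$-corruption of $P$. ∎

## 7 Reduction to Coarsenings and Proof of Main Theorem

**Proof of Theorem 1.3, part 1.** We remove the assumption on the weights by finding a gap among them. Let $F\ge1$ be an exponent that works in Theorem 1.2 for every number of components up to $k$. Put $\eta_0=c\epsilon/k$ for a small absolute constant $c$, and for $t=0,\dots,k$ define
$$\epsilon_t=\min\{\eta_t,\gamma(\eta_t)\},\qquad\tau_t=\epsilon_t^F,\qquad\eta_{t+1}=\tau_t/(2k).$$
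Let $\tau=\tau_k/2$. Run Theorem 1.2 with every $\epsilon_t$ and every number of components up to $k$. Then apply Fact 2.4 to the union of the lists.

For some $t\le k$, no weight of $M$ lies in $[\eta_{t+1},\eta_t)$. Let $M'$ be the sub-mixture of components with weight at least $\eta_t$. Then $\mathrm{TV}(M,M')\le\tau_t/2$, so $\widetilde M$ is a $\tau_t$-corruption of $M'$. With probability $0.9$, the list therefore contains a mixture within $\epsilon_t$ of a $(D,\epsilon_t)$-coarsening of $M'$.

Each part $M_S$ of this coarsening belongs to $\mathcal C$, has weights at least $\eta_t$, and satisfies $\nu_D(M_S)\le\gamma(\eta_t)$. By rigidity, it is within $\eta_t$ of $G(M_S)$. So the coarsening is within $\eta_t$ of $M'$, and the list contains a mixture within $3\eta_0$ of $\widetilde M$. The selected hypothesis is within $\epsilon$ of $M$.

If $\gamma$ is polynomial, all the parameters are polynomial in $\epsilon$. ∎

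**Proof of Theorem 1.3, part 2.** The class is not $(D-1)$-rigid. So there is $\eta>0$ such that, for every $\tau\in(0,1)$, some $M\in\mathcal C$ satisfies
$$\nu_{D-1}(M)\le3^{-D}\tau,\qquad\mathrm{TV}(M,G(M))>\eta.$$
After an affine map, $M$ has mean zero and identity covariance on some $\mathbb R^r$. Let $A$ be the corruption given by Lemma 6.2 with $m=D-1$.

Every rotation of $A\otimes\mathcal N(0,\mathrm{Id}_{d-r})$ is a $\tau$-corruption of a member of $\mathcal C$ whose distance from $\mathcal N(0,\mathrm{Id}_d)$ exceeds $\eta$. Also $\mathcal N(0,\mathrm{Id}_d)\in\mathcal C$, by heredity. A learner with error $\epsilon_0=\eta/2$ therefore solves the problem in Fact 6.1: check whether its output is within $\epsilon_0$ of $\mathcal N(0,\mathrm{Id}_d)$. ∎

If some non-Gaussian member of $\mathcal C$ has $\nu_{D-1}=0$, we can take $A=M$. The lower bound then holds without any corruption.

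## Appendix A: Computing the Pancake Degree

In this appendix, univariate components may have variance zero. A univariate mixture is *standard* if it has mean $0$ and variance $1$. It is *trivial* if all its components equal $\mathcal N(0,1)$. The characteristic functions of distinct Gaussians are linearly independent, so a nontrivial mixture differs from $\mathcal N(0,1)$ as a distribution.

Let $\mathcal U$ be a set of standard mixtures with at most $k$ components that contains the standardized one-dimensional marginals of all members of $\mathcal C$. Assume that $\mathcal U$ is closed under limits of parameters in which no weight tends to zero.

**Proposition A.1.** *Let $D\ge4$.*

1. *If no nontrivial member of $\mathcal U$ has $\nu_D=0$, then $\mathcal C$ is $D$-rigid. It is polynomially $D$-rigid if $\mathcal U$ is semialgebraic.*
2. *Suppose that $\mathcal C$ is closed under one-dimensional marginals and that $\mathcal U$ is the smallest set as above. If a nontrivial member of $\mathcal U$ has $\nu_D=0$, then the univariate members of $\mathcal C$ already violate $D$-rigidity.*

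*Proof.* For part 1, consider the members $\sum_jw_j\mathcal N(m_j,\sigma_j^2)$ of $\mathcal U$ with
$$\min_jw_j\ge\zeta,\qquad\max_j\big(|m_j|+|\sigma_j^2-1|\big)\ge\zeta.$$
Let $\gamma_1(\zeta)$ be the infimum of $\nu_D$ over this set, capped at $1$. The set is compact, so $\gamma_1(\zeta)>0$. If $\mathcal U$ is semialgebraic, Fact 2.6 gives $\gamma_1(\zeta)\ge\zeta^{O(1)}$.

Let $M\in\mathcal C$ have mean zero, identity covariance and weights at least $\eta$. Put $\zeta=c\eta^{3/2}$ for a small absolute constant $c$, and suppose that
$$\nu_D(M)\le\min\{\gamma_1(\zeta)/2,\ \zeta^2\}.$$
Taking a marginal does not increase $\nu_D$. Hence $\|\mu_j\|\le\zeta$ and $\|B_j\|_{\rm op}\le\zeta$ for all $j$.

For symmetric $Z$ with $\|Z\|=1$,
$$\langle K_4(M),Z\otimes Z\rangle=\sum_jw_j\Big(\langle B_j+\mu_j\mu_j^\top,Z\rangle^2+2\,\mathrm{tr}(B_jZB_jZ)+4\langle Z\mu_j,B_jZ\mu_j\rangle\Big).$$
The left side is at most $5\zeta^2$ by (2.2). The last two terms on the right contribute at least $-6\zeta^2$. Taking $Z=B_l/\|B_l\|$ gives $\|B_l\|=O(\zeta/\sqrt\eta)$ for every $l$. By Fact 2.5, every component is within $\eta$ of $\mathcal N(0,\mathrm{Id})$.

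For part 2, approximate the nontrivial member by univariate members of $\mathcal C$. Their weights stay bounded below, and their $\nu_D$ tends to zero. Their distance from $\mathcal N(0,1)$ stays bounded below, because total variation is lower semicontinuous under weak convergence. ∎

**Proof of Corollary 1.4.** In (a), (b) and (e), we apply Proposition A.1 to the standard univariate mixtures of the given type. These form semialgebraic sets.

*(a)* A nonzero linear combination of $k+1$ univariate Gaussian densities has at most $2k$ sign changes. This is proved in [KMV10] for distinct variances and follows in general by perturbation. Such a combination cannot be orthogonal to all polynomials of degree at most $2k$, since one of those polynomials has the same signs. After convolving with $\mathcal N(0,1)$ to smooth point masses, we conclude that only trivial mixtures match $2k$ moments.

Conversely, the $k$-point Gauss–Hermite quadrature convolved with $\mathcal N(0,1)$ is not Gaussian and matches $2k-1$ moments of $\mathcal N(0,2)$.

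*(b)* Matching four moments forces $\sum_jw_j\sigma_j^4=(\sum_jw_j\sigma_j^2)^2$, so all the variances are equal.

*(c)* Let $M$ have at least two components. Project onto the direction associated with component $1$, and translate so that the other components have mean zero. Component $1$ becomes $\mathcal N(\delta,s)$ with $\delta\ne0$, and only this component contributes to odd moments.

Suppose that the first five moments equal those of $\mathcal N(m,v)$. The moments of orders one, three and five give
$$m=w_1\delta,\qquad m^2+3v=\delta^2+3s,\qquad m^4+10m^2v+15v^2=\delta^4+10\delta^2s+15s^2.$$
Since $m^4+10m^2v+15v^2=\frac53(m^2+3v)^2-\frac23m^4$, we get $m^4=\delta^4$. Thus $w_1=1$, a contradiction.

Now consider all standard mixtures of this shape with weights at least $\eta$ and $\delta^2\ge\kappa\max_l\sigma_l^2$. They form a compact set, defined semialgebraically in $\eta$. On this set $\delta\ne0$, since the total variance is $1$. By Fact 2.6, $\nu_5\ge\eta^{O(1)}$ on it. So the only members of the class with weights at least $\eta$ and smaller $\nu_5$ are single Gaussians.

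*(d)* The upper bound follows from (a). For the lower bound, let $k=2r$, and let $T$ be the exit time of standard Brownian motion from $(-1,1)$. The classical identity $\mathbb Ee^{-z^2T/2}=1/\cosh z$ holds.

Let $T'$ be the $r$-point Gaussian quadrature for $T$, which matches its first $2r-1$ moments, and fix $c>\max T'$. The mixture of $\mathcal N(\pm1,c-T')$, with a uniform independent sign, has $k$ components and two distinct means. Its moment generating function is
$$\cosh z\cdot\mathbb Ee^{(c-T')z^2/2}=e^{cz^2/2}\big(1+O(z^{4r})\big).$$
So it is a non-Gaussian mixture that matches $2k-1$ moments of a Gaussian.

*(e)* Suppose that a nontrivial mixture with a common variance matches $4j$ moments of $\mathcal N(0,1)$. After deconvolving and rescaling, the distribution of its means also matches these moments. If $a$ is the largest absolute value of a mean, then
$$a^{4j}\ge(4j-1)!!,\qquad wa^{2j}\le(2j-1)!!.$$
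Hence $w^2\le((2j-1)!!)^2/(4j-1)!!\le2^{-j}$, so $j\le2\log_2(1/w)$.

*(f)* Both $\nu_D(P)$ and $\mathrm{TV}(P,G(P))$ are invariant under invertible affine maps and padding. There are finitely many sub-mixtures of $M$. For $D>m$, every non-Gaussian one has $\nu_D>0$, so a constant $\gamma$ suffices. For $D\le m$, one of them has $\nu_D=0$, and rigidity fails. ∎
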